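\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumptions}[lemma]{Assumptions}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

\begin{document}

\title[Entire curves through countable sets]{Entire curves through countable sets: the growth threshold for Rational Connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campana and Winkelmann showed that every countable subset of a rationally connected projective manifold lies on an entire curve of order zero. We prove a converse with the optimal growth bound: if every countable subset of a projective manifold lies on an entire curve with $T(r)=O(\log^2r)$, then the manifold is rationally connected.

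We next show that curves of finite order through all countable sets exist only on `special' manifolds. This is, for finite order, one implication of a conjecture of Campana.

We finally show that $\log^2r$ cannot be replaced by any function of faster growth. On a Kummer surface, every countable set outside the exceptional curves lies on an entire curve with $T(r)\le\gamma(r)\log^2r$, where $\gamma$ tends to infinity as slowly as one wishes. The existence theorem in order zero thus extends to some manifolds which are not uniruled.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to turn the theorem of Campana and Winkelmann on dense entire curves \cite{CW} into a characterisation of rational connectedness, and to find the exact rate of growth at which this characterisation breaks down.

Their theorem puts any countable subset of a rationally connected projective manifold on an entire curve, whose characteristic function $T(r)$ may be taken barely larger than $\log r$. For an arbitrary projective manifold $X$ we prove the following.
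\begin{itemize}
\item If every countable subset lies on an entire curve with $T(r)=O(\log^2r)$, then $X$ is rationally connected. With $o(\log^2r)$, pairs of points suffice.
\item Both bounds are optimal, as Kummer surfaces show.
\item If every countable subset lies on an entire curve of finite order, then $X$ is special.
\end{itemize}

The existence theorem of \cite{CW} has recently been much strengthened. Rationally connected manifolds are algebraically Oka-1 by Du, Guo and Xie \cite{DGX}, and Oka by An, Du, Guo, Wang and Xie \cite{ADGWX}. Without a growth condition, curves through countable sets do not detect rational connectedness. They exist on tori and on Kummer surfaces (see \cite{BL}, \cite{AF}), and the Oka property has been announced for all K3 surfaces \cite{Op}.

The closest earlier converse is \cite{CW2}: a non-degenerate meromorphic map $\C^n\dasharrow X$ of order less than $2$, with $n=\dim X$, forces $X$ to be rationally connected. Likewise, $\C^n$-dominable manifolds are special (\cite{KO}, \cite{Ca}). These proofs pull back a volume form by a single equidimensional map. We are given instead one curve for each tuple of points, and these curves need not form holomorphic families. Jet differentials \cite{De} constrain the derivatives of a curve, but do not directly constrain its values at distinct points.

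Our approach is to replace large discs by algebraic curves of controlled degree, and to play the volume decreasing argument of \cite{KO} against B\'ezout's theorem. Estimating the measure of an image by a Jacobian times an algebraic complexity is Yomdin's idea \cite{YC}. The selection of points in fibres is the critical point method of real algebraic geometry \cite{BPR}. Measure estimates for finite-dimensional approximants of entire curves also appear in \cite{KH}, where the equation of a hypersurface is the generic datum. On Kummer surfaces we round the periods of a large holomorphic form to lattice vectors, one at a time. This is in the spirit of Green's density criterion for Noether--Lefschetz loci \cite{Vo}.

We do not know how to remove the finite order hypothesis from the third statement above. Nor do we prove that all special manifolds contain dense entire curves.

\section{Brief review of growth and classification}

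All manifolds are connected, and `almost every' refers to Lebesgue measure. We write $\Delta_r=\{|z|<r\}$. Given a K\"ahler form $\omega$ on $X$ and an entire curve $h:\C\to X$, put
\[
T_h(r)=\int_0^r\frac{dt}{t}\int_{\Delta_t}h^*\omega .
\]
The lower order of $h$ is $\liminf_{r\to\infty}\log T_h(r)/\log r$. We use two elementary facts. First, $T_{h(\cdot+a)}(r)\le T_h(2r)+O(1)$, so the origin may be moved. Second, if $\Phi:X\dasharrow Y$ is a rational map of projective manifolds defined at some point of $h(\C)$, then $T_{\Phi\circ h}\le C\,T_h+O(1)$, with $C$ independent of $h$.

Recall that $X$ is `special' if there is no $p>0$ and no line bundle $L\subset\Omega^p_X$ with $\kappa(X,L)=p$. Campana conjectured that this holds if and only if every countable subset of $X$ lies on an entire curve (\cite{Ca}; see \cite[\S4, property 1.5]{CW}).

The following results will be used.

\smallskip
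1. (\cite[Theorem 5.2 and \S10]{CW}.) Let $X$ be rationally connected, $M\subset X$ countable, and $\gamma(r)\to\infty$. Then some entire curve through $M$ satisfies $T(r)\le\gamma(r)\log r$ for large $r$.

2. (\cite{GHS}, \cite{BDPP}.) If $X$ is not rationally connected, there is a dominant rational map from $X$ to a projective manifold $Y$ of positive dimension with $K_Y$ pseudo-effective.

3. (\cite{Bo}, \cite{Ca}.) If $X$ is not special, there are a dominant rational map $X\dasharrow Y$ with $p=\dim Y>0$, an integer $m>0$, and a finite-dimensional space $V$ of meromorphic $m$-canonical forms on $Y$, as follows. The space $V$ defines a generically finite map, and its elements pull back to holomorphic sections of $\mathrm{Sym}^m\Omega^p_X$.

4. (\cite[Theorem 2.1]{AK}.) After modifying source and target, a dominant map of projective varieties becomes a toroidal morphism $\Phi:(X',E')\to(Y,E)$ of projective manifolds with simple normal crossing divisors. In particular $\Phi^{-1}(E)\subset E'$, and $\Phi^*\Omega^1_Y(\log E)$ is a subbundle of $\Omega^1_{X'}(\log E')$.

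5. (\cite[Example 12.3.1]{Fu}.) Define the degree of an affine algebraic set as the sum of the degrees of its components. Intersecting with a hypersurface of degree $d$ multiplies it by at most $d$.

\section{Rationally connected and special manifolds}

Our results are the following three theorems.

\begin{theorem}\label{main}
For a complex projective manifold $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is rationally connected.
\item For every $\gamma(r)\to\infty$, every countable subset of $X$ lies on an entire curve with $T(r)\le\gamma(r)\log r$ for large $r$.
\item Every countable subset of some non-empty open set $U\subset X$ lies on an entire curve with $\liminf T(r)/\log^2r<\infty$.
\item The pairs of points lying on an entire curve such that $\liminf T(r)/\log^2r=0$ do not form a null set in $X^2$.
\end{enumerate}
More precisely, if $X$ is not rationally connected, there is $c_X>0$ such that, for $k\ge2$ and almost every $(x_1,\dots,x_k)\in X^k$, every entire curve through $x_1,\dots,x_k$ satisfies
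\[
\liminf_{r\to\infty}\frac{T(r)}{\log^2r}\ge c_X\,k^2 .
\]
\end{theorem}

\begin{theorem}\label{special}
Let $X$ be a projective manifold which is not special. There is $c_X>0$ such that, for $k\ge2$ and almost every $(x_1,\dots,x_k)$, every entire curve through $x_1,\dots,x_k$ has lower order at least $c_X\log k$.

In particular, almost every sequence of points of $X$ lies on no entire curve of finite lower order.
\end{theorem}

\begin{theorem}\label{kummer}
Let $X$ be the Kummer surface of an abelian surface, and let $M\subset X$ be a countable set disjoint from the $16$ exceptional curves. For every $\gamma(r)\to\infty$ there is an entire curve through $M$ with $T(r)\le\gamma(r)\log^2r$ for large $r$. If $M$ is finite, there is one with $T(r)=O(\log^2r)$.
\end{theorem}

Since a Kummer surface is not uniruled, the growth conditions in (iii) and (iv) of Theorem \ref{main} cannot be relaxed.

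\section{Entire curves through general points}

\subsection{The main inequality}

\begin{assumptions}\label{ass}
In this section $Y\subset\P_{n'}$ is a projective manifold of dimension $n\ge1$, with hyperplane class $H$. The first $n+1$ coordinates $X_0,\dots,X_n$ define a finite map $\pi:Y\to\P_n$. We are given a reduced simple normal crossing divisor $E$, an effective $\Q$-divisor $Z$ whose support contains $E$, and $c\ge0$, such that
\[
K_Y+E-Z-cH\quad\text{is pseudo-effective.}
\]
The case $E=Z=0$ is allowed.
\end{assumptions}

\begin{definition}
A holomorphic curve $f$ in $Y$, not contained in the support of $Z$, is \emph{admissible} if $\ord_af^*Z\ge1$ for every $a\in f^{-1}(E)$.
\end{definition}

For an entire curve $g$ in $Y$, write $\pi\circ g=[G]$ with $G:\C\to\C^{n+1}\setminus\{0\}$. We normalise $T(r)$ as the mean of $\log|G|$ on $|z|=r$, minus $\log|G(0)|$.

\begin{theorem}\label{ineq}
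There is $C>0$ with the following property. Let $k\ge1$. For almost every $(y_1,\dots,y_k)\in Y^k$, every non-constant admissible entire curve $g$ through $y_1,\dots,y_k$ with $g(0)=y_1$ satisfies
\begin{equation}\label{eq:main}
ck\,T(r/2)+(n-1)\binom k2\log r\le C\,\frac{T(R)}{\log(R/6r)}+O(1)
\end{equation}
for all large powers $r$ of $2$ and all $R\ge24r$. The term $O(1)$ is independent of $r$ and $R$.
\end{theorem}

It is essential that $C$ does not depend on $k$. Below, $C$ denotes constants depending only on the data of \ref{ass}.

We first make some choices. The $\Q$-line bundle $K_Y+E-Z$ has a singular metric with local weights $\varphi$ such that $\varphi-c\log\sum_{j\le n}|X_j|^2$ is plurisubharmonic. If $\alpha$ is a local generator of $K_Y+E$ and $s_Z$ a local (multivalued) equation of $Z$, then
\[
\mu=e^{\varphi}|s_Z|^2|\alpha|^2
\]
is a globally defined measure on $Y$, with almost everywhere positive density.

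Cover $Y$ by finitely many compact sets, on each of which some rational functions $t_1,\dots,t_n$ are \'etale coordinates and $E$ is a union of coordinate hyperplanes. Since the support of $Z$ contains $E$, there is $\varepsilon>0$ such that on these sets
\begin{equation}\label{eq:mu}
\mu\le C\prod_j|t_j|^{2\varepsilon-2}\,|dt_1\wedge\dots\wedge dt_n|^2 .
\end{equation}
Finally, choose a homogeneous polynomial $B(X_0,\dots,X_n)$, of degree $b$, which vanishes on the branch locus of $\pi$ and on the images of $Z$ and of the divisors of all the $t_j$.

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lift}
Let $G_t:\Delta_r\to\C^{n+1}\setminus\{0\}$, $t\in[0,1]$, be a continuous family of holomorphic maps. Assume that $B(G_t)$ does not vanish outside finitely many distinct points $a_j(t)\in\Delta_r$ which depend continuously on $t$. Then a lift $f_0:\Delta_r\to Y$ of $[G_0]$ extends uniquely to a continuous family of holomorphic lifts $f_t$ of $[G_t]$. The orders at $a_j(t)$ of $f_t^*Z$, and of the pull-backs of the components of $E$, are independent of $t$.
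\end{lemma}

\begin{proof}
The complement of the paths $a_j$ in $[0,1]\times\Delta_r$ is a trivial fibre bundle over $[0,1]$, and $\pi$ is a covering over $\{B\ne0\}$. This gives $f_t=[G_t:y_t]$ outside the $a_j(t)$. As $\pi$ is a finite linear projection, $|y_t|\le C|G_t|$. So $y_t$ extends holomorphically, and it is continuous in $t$ by Cauchy's formula. The divisors in question can only meet $f_t$ at the $a_j(t)$, and Hurwitz's theorem gives the last claim.
\end{proof}

In the next lemma there are many variables $u$ of small degree, and few variables $t$ of large degree. Let $\iota:\C^m\times\C^s\to\C^{m'}$ send $(u,t)$ to $u$ together with all non-constant monomials in $t$ of degree at most $e$. Its image has degree $e^s$. A polynomial of degree at most $d$ in $u$ and at most $e$ in $t$ is the pull-back by $\iota$ of a polynomial of degree at most $d+1$.

\begin{lemma}\label{select}
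Let $Q\ge0$ be a real polynomial on $\R^m\times\R^s$, of degree at most $d$ in $u$ and at most $e$ in $t$, where $d,e\ge1$. Assume that $\mathcal G=\{Q=0\}$ is compact, and let $x:\mathcal G\to\R^p$ be given by the last $p\le s$ coordinates. Then there is an algebraic set $W\subset\C^{m+s}$ with
\[
\dim W\le p,\qquad\deg\iota(W)\le e^s(d+1)^{m+s},
\]
which meets every connected component of every fibre of $x$.
\end{lemma}

\begin{proof}
Let $v$ denote the coordinates other than $x$. For a real vector $a$, consider the equations
\[
\nabla_vQ+2\epsilon(v-a)=0
\]
in the complex variables $(v,x,\epsilon)$. In $\{\epsilon\ne0\}$ they define the fibre over $a$ of the map $v+\nabla_vQ/2\epsilon$. For generic $a$ this fibre has dimension at most $p+1$. Let $W$ be the intersection of its closure with $\{\epsilon=0\}$. Then $\dim W\le p$, and B\'ezout's inequality bounds the degree.

Fix $x$ and a component $\mathcal C$ of its fibre. Choose a compact neighbourhood of $\mathcal C$ in the $v$-space containing no other zero of $Q(\cdot,x)$. For small $\epsilon>0$, the minimum of $Q+\epsilon|v-a|^2$ on this neighbourhood is attained at an interior point, which solves our equations. As $\epsilon\to0$, these points accumulate at a point of $\mathcal C\cap W$.
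\end{proof}

\subsection{The volume swept out by polynomial curves}

Fix $k$, closed balls $\beta_1,\dots,\beta_k$ in $\C^n=\{X_0\ne0\}$ disjoint from $\{B=0\}$, and inverse branches $\sigma_i:\beta_i\to Y$ of $\pi$. Fix also a large integer $\rho$. Let $K\subset\prod\beta_i$ be the set of $x=(x_i)$ such that each $\sigma_i^*\mu$ has density at least $1/\rho$ at $x_i$. Constants $C'$ may depend on these choices and on $k$.

Let $r>\rho$, and let $D\ge1$, $N\ge0$ be integers. Define $S(r,D,N)$ as the set of $x\in K$ for which there exist a polynomial map $G:\C\to\C^{n+1}\setminus\{0\}$ of degree at most $D$, and points $z_1=0,z_2,\dots,z_k$ with $|z_i|\le\rho$, such that:

\smallskip
(a) $[G]$ has an admissible lift $f:\Delta_{3r}\to Y$ with $f(z_i)=\sigma_i(x_i)$ for all $i$;

(b) there are a linear form $\ell$ of norm $1$ and a monic divisor $q$ of $\ell(G)$, of some degree $\nu$, such that for all $i$
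\[
|\ell(G(z_i))|\ge|G(z_i)|/\rho,\qquad|q(z_i)|\le r^\nu e^{-N}.
\]

Condition (b) is an algebraic substitute for a lower bound on the characteristic function. Indeed, the mean of $\log|q|$ on a circle of radius $r$ is at least $\nu\log r$, and $\log|\ell(G)/q|$ is subharmonic. Hence
\begin{equation}\label{eq:T}
\frac1{2\pi}\int_0^{2\pi}\log|G(z_i+re^{\sqrt{-1}\theta})|\,d\theta-\log|G(z_i)|\ge N-\log\rho .
\end{equation}

\begin{proposition}\label{volume}
Put $\Gamma(r,N)=ckN+(n-1)\binom k2\log r$. The outer measure of $S(r,D,N)$ is at most $C'e^{C_0D-2\Gamma(r,N)}$, where $C_0$ depends only on the data of \ref{ass}.
\end{proposition}

\begin{proof}
\emph{Step 1: a compact algebraic parameter space.} The polynomial $h=B(G)$ is non-zero, of degree at most $bD$. Among $bD+1$ fixed radii in $[2r,3r]$ there is one, $r'$, such that $h$ has no zero on $|z|=r'$. We may fix $r'$, $\nu$, and the number $l$ of distinct zeros of $h$, since there are only $O(D^3)$ choices.

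For every large $L$ there are auxiliary polynomials of degree at most $bD$, with $u$ monic of degree $l$, such that
\begin{gather*}
\sum A_jG_j=1,\qquad h'u=hv,\qquad U_1u+U_2u'=1,\qquad\ell(G)=q\tilde q,\\
|h|^2=L^{-1}+|U_3|^2\quad\text{on }|z|=r'.
\end{gather*}
The last identity comes from the Fej\'er--Riesz theorem.

Let $\mathcal G$ be the set of all tuples consisting of the coefficients of $G,\ell,q$ and of the auxiliary polynomials, and of the points $z_i,x_i$, subject to the following conditions:
\begin{itemize}
\item the identities above and the inequalities in (b);
\item $|z_i|\le\rho$, $x_i\in\beta_i$, and $G_j(z_i)=x_{ij}G_0(z_i)$ for $j\ge1$;
\item the vector of all coefficients has norm at most $L$.
\end{itemize}
We introduce slack variables for the inequalities and sum the squares of the equations. Then $\mathcal G$ is as in Lemma \ref{select}, with $t=(z_i,x_i)$ and
\[
p=2nk,\qquad m\le CD+C',\qquad s\le C',\qquad d\le C,\qquad e\le CD.
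\]

Along a path in $\mathcal G$, the zeros of $u$ stay distinct. The multiplicities of $h$ are the residues of $v/u$, so they are constant. No zero of $h$ crosses the circle $|z|=r'$. By Lemma \ref{lift}, the set $\mathcal G^+$ where (a) holds on $\Delta_{r'}$ is therefore a union of connected components of $\mathcal G$. For $w\in\mathcal G^+$, the lift $f_w$ is determined by $f_w(0)=\sigma_1(x_1)$.

Each $x$ under consideration lies in $x(\mathcal G^+)$ for all large $L$. It thus suffices to bound the measure of $x(\mathcal G^+)\cap K$ independently of $L$.

Lemma \ref{select} gives an algebraic set $W$ with $x(\mathcal G^+\cap W)=x(\mathcal G^+)$. After removing a semialgebraic set of dimension less than $p$, whose image is null, $\mathcal G^+\cap W$ becomes a real analytic $p$-manifold $\mathcal W$ contained in the smooth $p$-dimensional locus of $W$. The lifts $f_w$ are real analytic in $w\in\mathcal W$. This is clear away from the zeros of $h$, and follows everywhere from Cauchy's formula.

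\smallskip
\emph{Step 2: the Jacobian is small at the centre.} For $\tau\in\C^k$ with $|\tau_i|\le r$, put $\zeta_i=z_i+\tau_i\in\Delta_{r'}$ and
\[
e_\tau:\mathcal W\to Y^k,\qquad e_\tau(w)=(f_w(\zeta_i))_i .
\]
Let $\Psi(\tau)$ be the pull-back by $e_\tau$ of $\alpha\boxtimes\dots\boxtimes\alpha$, multiplied by $\prod_i(e^{\varphi/2}|s_Z|)(f_w(\zeta_i))$. This is a complex $nk$-form on $\mathcal W$, defined up to a factor of modulus one. So
\[
J(\tau,\tau')=\bigl|\Psi(\tau)\wedge\overline{\Psi(\tau')}\bigr|
\]
is a well-defined density on $\mathcal W$. On $x^{-1}(K)$, the Jacobian of $x$ is at most $C'J(0,0)$.

Fix $w$. The derivative of $e_\tau$ along a tangent vector $\partial$ of $\mathcal W$ has components
\[
(\partial f_w)(\zeta_i)+(\partial z_i)\,f_w'(\zeta_i),
\]
which are holomorphic in $\tau$. Thus the coefficients of $e_\tau^*(\alpha^{\boxtimes k})$ are $nk\times nk$ minors of a matrix which is meromorphic in $\tau$ and has $n$ rows for each $i$. We make two observations about these minors.

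First, let $a=a(w)\in f_w^{-1}(E)$, and let $t_j=0$ be a component of $E$ through $f_w(a)$. By Lemma \ref{lift}, $t_j\circ f_w$ is $(z-a(w))^{\mu_j}$ times a unit, with $\mu_j$ locally constant in $w$. The row of $dt_j/t_j$ therefore has polar part $\mu_j(\partial z_i-\partial a)/(\zeta_i-a)$. These polar parts are proportional as $j$ varies. So the minors have at most a simple pole along $\zeta_i=a$, which is compensated by $s_Z$ because $f_w$ is admissible.

Second, at a general point of $\{\zeta_i=\zeta_j\}$, the $i$-th and $j$-th groups of rows differ by $(\partial z_i-\partial z_j)f_w'$, a matrix of rank at most one. So the minors vanish there to order at least $n-1$.

It follows that
\[
\log J(\tau,\tau')-c\sum_i\log|G(\zeta_i)|-(n-1)\sum_{i<j}\log|\zeta_i-\zeta_j|
\]
is plurisubharmonic in $\tau$, or identically $-\infty$. The analogous statement holds in $\tau'$. We apply the mean value inequality on the tori $|\tau_i|=r$ and $|\tau_i'|=r$. The mean of $\log|\zeta_i-\zeta_j|$ is at least $\log r$, while $|z_i-z_j|\le2\rho$. Using \eqref{eq:T} and Jensen's inequality, we get
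\begin{equation}\label{eq:J}
J(0,0)\le C'e^{-2\Gamma(r,N)}\int J(\tau,\tau')\,d\tau\,d\tau',
\end{equation}
where $d\tau$ and $d\tau'$ are the normalised measures on the tori.

\smallskip
\emph{Step 3: B\'ezout's theorem on the boundary.} For each $w$, almost all $(\tau,\tau')$ are such that no $\zeta_i$ or $\zeta_i'$ is a zero of $h$. We may ignore the other triples $(w,\tau,\tau')$. Fix $(\tau,\tau')$. With $\theta=\arg t$ we have
\[
|t|^{\varepsilon-1}dt=e^{\sqrt{-1}\theta}\bigl(\varepsilon^{-1}d|t|^\varepsilon+\sqrt{-1}\,|t|^\varepsilon d\theta\bigr).
\]
By \eqref{eq:mu}, $J(\tau,\tau')$ is thus bounded by a constant $C'$ times a sum of at most $C'$ densities $|d\vartheta_1\wedge\dots\wedge d\vartheta_p|$. Each of these is defined on a part of $\mathcal W$. Each $\vartheta$ is a function $|t_j|^\varepsilon$ or $\arg t_j$, evaluated at some $f_w(\zeta_i)$ or $f_w(\zeta_i')$, and so has bounded range. By the area formula, it suffices to bound the number of regular points in a fibre of $(\vartheta_1,\dots,\vartheta_p)$.

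Write the $2k$ points $f_w(\zeta)$ as $[G(\zeta):y]$, and adjoin the real and imaginary parts of the vectors $y$ as new variables. They satisfy the real and imaginary parts of the equations of $Y$. Fixing $|t_j|$ or $\arg t_j$ imposes one more real polynomial equation. Altogether there are at most $C'$ equations. They have degree at most $C$ in the coefficients of $G$ and in $y$, and at most $CD$ in the $z_i$. Taking $e$ to be a large enough multiple of $D$, they have degree at most $C$ after the embedding $\iota$.

At the points considered, $\pi$ is \'etale, and the tangent space of $W$ is the complexification of that of $\mathcal W$. So a regular point of the fibre gives an isolated complex solution of these equations over $W$. Hence
\[
\int_{\mathcal W}J(\tau,\tau')\le C'e^s(d+1)^{m+s}\le C'D^{C'}C^D .
\]
We integrate \eqref{eq:J} over $\mathcal W$. The powers of $D$ are absorbed by increasing $C_0$ by $1$ and enlarging $C'$, which gives the proposition.
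\end{proof}

\subsection{Approximation by polynomial curves}

\begin{lemma}\label{approx}
Assume that $\rho$ is large in terms of $k$. Let $g$ be an admissible entire curve with $g(z_i)=\sigma_i(x_i)$, where $x\in K$, $z_1=0$ and $|z_i|\le\rho$. For large $r$ and $R\ge24r$ there is an integer
\[
D\le C\,\frac{T(R)}{\log(R/6r)}+O(1)
\]
such that $x\in S(r,D,N)$ whenever $0\le N\le T(r/2)-O(1)$. The terms $O(1)$ are independent of $r$ and $R$.
\end{lemma}

\begin{proof}
Write $\pi\circ g=[G^*]$. After dividing by an outer function, we may assume that $|G^*|\le1$ on $\overline{\Delta}_R$ and $|G^*(0)|=e^{-T(R)}$.

The mean of $\log(|G^*|/|\ell(G^*)|)$ on $|z|=r/2$ is non-negative, and its average over all unit forms $\ell$ is a constant. So we may choose $\ell$ for which this mean is at most $C$ and the first inequality of (b) holds for $G^*$. Let $q$ be the monic polynomial whose zeros $a$ are those of $\ell(G^*)$ in $\Delta_{r/2}$, and let $N_\ell$ be the counting function of $\ell(G^*)$. By Jensen's formula,
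\[
\log\frac{r^\nu}{|q(z_i)|}\ge\sum_a\log\frac r{|a|+\rho}\ge N_\ell(r/2)-N_\ell(\rho)\ge T(r/2)-O(1).
\]

Put $P=\ell B$ and $F=P(G^*)$. Then $|F|\le C$ on $\overline\Delta_R$, and $\log|F(0)|\ge-(b+1)T(R)-O(1)$. Let $q_1$ be the monic polynomial formed with the zeros of $F$ in $\Delta_{6r}$. Its degree satisfies
\[
n_1\le\frac{(b+1)T(R)+O(1)}{\log(R/6r)}.
\]
Set $\Theta=(18r)^{n_1}$. Then $|q_1|\le\Theta$ on $\Delta_{6r}$ and $|q_1|\ge\Theta$ on $|z|=R$. So $\log(C|q_1|/\Theta|F|)$ is a non-negative harmonic function on $\Delta_{6r}$, and Harnack's inequality gives
\[
|F|\ge\frac{|q_1|}{\Theta}\,e^{-3(b+1)T(R)-O(1)}\quad\text{on }\Delta_{3r}.
\]

Let $G$ be the Hermite interpolation polynomial of $G^*$ at the zeros of $q_1z^{n_2}\prod_i(z-z_i)$. Cauchy's formula for the remainder, on $|z|=R$, gives
\[
|G-G^*|\le2\,\frac{|q_1|}{\Theta}\Bigl(\frac{3r}R\Bigr)^{n_2}\quad\text{on }\Delta_{3r}.
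\]
Put $G_t=G^*+t(G-G^*)$ for $t\in[0,1]$. We can choose
\[
n_2\le\frac{3(b+1)T(R)+O(1)}{\log(R/3r)}+1
\]
such that $|P(G_t)-F|\le|F|/2$ on $\Delta_{3r}$. Then $P(G_t)$ has the same zeros as $F$ in this disc. At these zeros $G_t=G^*$, so $G_t$ does not vanish on $\Delta_{3r}$.

Lemma \ref{lift} now deforms $g$ into an admissible lift of $[G]$. Its values at the $z_i$ do not move, because $G_t(z_i)$ is constant. Moreover $q$ divides $\ell(G)$. Finally, we divide $G$ by the common factor of its components, which has no zero in $\Delta_{3r}$. Conditions (a) and (b) then hold with $D=n_1+n_2+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
We may assume that the left side of \eqref{eq:main} is not identically zero. Countably many choices of $\beta_i,\sigma_i,\rho$ account for almost all tuples and for all positions $z_i$, so we fix one such choice.

Consider the triples $(r,D,N)$ in which $r>\rho$ is a power of $2$ and $C_0D\le\Gamma(r,N)$. We require $N=0$ if $c=0$, and $N\ge\frac12\log r$ if $c>0$. By Proposition \ref{volume}, the sum over $D$ of the outer measures of the $S(r,D,N)$ is at most $C'e^{-\Gamma(r,N)}$. This is summable over $r$ and $N$. By the Borel--Cantelli lemma, almost every $x\in K$ lies in only finitely many of these sets.

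For such an $x$, apply Lemma \ref{approx}. If $c=0$, take $N=0$. If $c>0$, take the largest $N$ allowed; it exceeds $\frac12\log r$ for large $r$, since $T(r)\ge\log r-O(1)$. For large $r$ we must then have $\Gamma(r,N)<C_0D$, which is \eqref{eq:main}.
\end{proof}

\section{Manifolds dominating a non-uniruled or general type base}

We use below that a dominant rational map $X\dasharrow Y$ pulls back null sets of $Y^k$ to null sets of $X^k$.

\subsection{Manifolds which are not rationally connected}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is not rationally connected, and let $X\dasharrow Y$ be dominant with $n=\dim Y\ge1$ and $K_Y$ pseudo-effective. An entire curve through almost any $k\ge2$ points of $X$ induces a non-constant entire curve $g$ in $Y$. It suffices to prove the lower bound for $g$.

If $n=1$, then $Y$ is elliptic and $T_g(r)$ is at least a positive multiple of $r^2$. If $n\ge2$, apply Theorem \ref{ineq} with $E=Z=0$, $c=0$ and $R=r^2$. It gives
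\[
\binom k2\log r\le C\,\frac{T_g(r^2)}{\log(r/6)}+O(1)
\]
for large powers $r$ of $2$. As $T_g$ is increasing, the last assertion of the theorem follows.

This assertion contradicts (iv). It also contradicts (iii): in almost every sequence of points of $U$, the first $k$ terms avoid the exceptional null set for every $k$. So each of (iii) and (iv) implies (i). The implication (i)$\Rightarrow$(ii) is the theorem of \cite{CW}, and (ii) clearly implies (iii) and (iv).
\end{proof}

\subsection{Manifolds which are not special}

An entire curve of $X$ may meet divisors which are contracted by the fibration onto the base. Its image then need not respect the multiplicities of the orbifold base. This is why we work with admissible curves.

\begin{lemma}\label{base}
If $X$ is not special, there are a dominant rational map $X\dasharrow Y$ and divisors $E,Z$ satisfying \ref{ass} with $c>0$, such that every entire curve of $X$ meeting a certain dense Zariski open set induces an admissible curve in $Y$.
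\end{lemma}

\begin{proof}
Take $Y$, $p$, $m$ and $V$ as in result 3 of \S2. After modifications, we may assume that the moving part of $V$ is free, and that the map is a toroidal morphism $\Phi:(X',E')\to(Y,E)$, with $X'$ a modification of $X$.

Write an element of $V$ locally as $u\alpha^m$, with $\alpha$ a generator of $K_Y+E$. The logarithmic form $\Phi^*\alpha$ vanishes nowhere, and $\Phi^*(u\alpha^m)$ is holomorphic. So $u$ is holomorphic, and $V\subset H^0(Y,m(K_Y+E))$. Let $mZ$ be the fixed divisor. Then $K_Y+E-Z$ is big, which provides $c>0$.

Let $t\mapsto h(t)$ be a germ of curve in $X'$, not contained in $E'$, with $\Phi(h(0))\in E$. Choose coordinates $x_l$ centred at $h(0)$ in which $E'=\{x_1\cdots x_a=0\}$. Write $x_l\circ h=t^{v_l}u_l(t)$, where $u_l(0)\ne0$ for $l\le a$ and $v_l=0$ for $l>a$. Define $\tilde h(t,s)$ by $x_l=t^{v_l}(u_l(t)+s_l)$.

The fields $\partial/\partial s_l$ map to a frame of $T_{X'}(-\log E')$, so their images span $T_Y(-\log E)$. The image of $t\,\partial/\partial t$ in $T_Y(-\log E)$ is non-zero at the origin, because its components include the orders of contact of $\Phi\circ h$ with $E$. Hence $(\Phi\circ\tilde h)^*\alpha$, evaluated on $\partial/\partial t$ and on $p-1$ suitable fields $\partial/\partial s_l$, is a unit divided by $t$.

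Choose $u\alpha^m\in V$ such that $u$ is a local equation of $mZ$. Its pull-back by $\Phi\circ\tilde h$ is holomorphic, so $t^m$ divides $u\circ\Phi\circ h$. This proves admissibility. As $\Phi$ is surjective, it also shows that the support of $Z$ contains $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Apply Theorem \ref{ineq} to the induced curve $g$ given by Lemma \ref{base}. Take $R=\lambda r$, where $\lambda\ge32$ is a power of $2$ such that $c\log(\lambda/6)\ge2C$. Since $T_g$ is unbounded, we get
\[
T_g(\lambda r)\ge2k\,T_g(r/2)-O(1)\ge\tfrac32k\,T_g(r/2)
\]
for all large powers $r$ of $2$. The lower order of $g$, and hence that of the given curve, is thus at least $\log(3k/2)/\log(2\lambda)$.
\end{proof}

The same argument with $k=1$, $Y=X$ and $E=Z=0$ gives:

\begin{corollary}
If $X$ is of general type, there is $\rho_X>0$ such that the non-constant entire curves of lower order less than $\rho_X$ cover a null set of $X$.
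\end{corollary}

\section{Curves of order zero on Kummer surfaces}

Let $A=\C^2/\Lambda$, and let $X$ be the minimal resolution of $A/\pm1$. We construct a double cover $\Sigma$ of $\C$, with involution $\sigma$, and a holomorphic form $\eta=(\eta_1,\eta_2)$ on $\Sigma$ with $\sigma^*\eta=-\eta$ and periods in $\Lambda$. The complex structure of $\Sigma$ is one of the unknowns. It is recovered from the equation $\eta_1\wedge\eta_2=0$.

\subsection{A model}

Let $\Sigma$ be the surface $y^2=\prod_{\nu\ge0}(1-2^{-\nu}z)$, with $\sigma(z,y)=(z,-y)$. The words `odd' and `even' refer to $\sigma$. Let $b_\nu$ be the point over $z=2^\nu$, and choose a point $p_\nu$ over $z=-2^\nu$. We divide $\Sigma$ into the blocks
\[
\Sigma_0=\{|z|\le2^{1/2}\},\qquad\Sigma_\nu=\{2^{\nu-1/2}\le|z|\le2^{\nu+1/2}\}\quad(\nu\ge1).
\]
Up to $z\mapsto4z$, there are only finitely many blocks with their neighbourhoods. We choose charts accordingly, and write $\|\cdot\|_\nu$ for the $C^{1/2}$-norm of forms on $\Sigma_\nu$.

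For $\nu\ge1$, let $\gamma_\nu$ be the closed curve over $[2^{\nu-1},2^\nu]$. These curves form a basis of $H_1(\Sigma,\Z)$. We have $\gamma_\mu\cdot\gamma_\nu=\pm1$ if $|\mu-\nu|=1$, and $\gamma_\mu\cdot\gamma_\nu=0$ otherwise. Choose uniformly bounded odd closed forms $\Theta_\nu$, Poincar\'e dual to $\gamma_\nu$ and supported near it.

Given $a_0>0$ and numbers $t_j\in[0.99,1]$, put
\begin{gather*}
P(z)=\prod_{j\ge1}\Bigl(1+\frac z{t_j2^{2j+1/2}}\Bigr),\qquad a_\nu=a_0\prod_{2j\le\nu}t_j^{-1},\\
\eta^0=a_0\,\bigl(P(z),P(\sqrt{-1}\,z)\bigr)\frac{dz}y .
\end{gather*}
Compare the $j$-th factor of $P$ with the square roots of the factors of index $2j$ and $2j+1$ in $y^2$. This shows that, near $\Sigma_\nu$, the holomorphic form $\eta^0/a_\nu$ is bounded above and away from zero. All constants in this section are independent of $a_0$ and of the $t_j$.

Fix a small $\delta>0$. A \emph{solution} is a closed odd $\C^2$-valued $1$-form $\eta$ such that
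\[
\eta_1\wedge\eta_2=0,\qquad\|\eta-\eta^0\|_\nu\le\delta a_\nu\quad\text{for all }\nu .
\]
The components of a solution span the $(1,0)$-forms of a complex structure, whose Beltrami coefficient is $O(\delta)$ in $C^{1/2}$. For this structure, $\sigma$ and $\eta$ are holomorphic. We use the following standard consequences of the theory of the Beltrami equation \cite{AIM}, valid for small $\delta$.
\begin{itemize}
\item The new holomorphic charts may be taken uniformly close to the old ones in $C^{1,1/2}$.
\item The quotient $\Sigma/\sigma$ is a plane. It has a coordinate $w$, vanishing at $z=0$, such that $z\mapsto w$ is $(1+O(\delta))$-quasiconformal.
\item By compactness of normalised quasiconformal maps, $w/w(b_\nu)$ is uniformly close to $z/2^\nu$ near $\Sigma_\nu$. In particular the numbers $r_\nu=|w(b_\nu)|$ satisfy $1.9\le r_{\nu+1}/r_\nu\le2.1$.
\end{itemize}

\subsection{Correcting a bounded perturbation}

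Fix a constant $C_1$, large in terms of $\Lambda$.

\begin{lemma}\label{step}
For each $k\ge0$ there is $K_k\ge1$ with the following property. Let $\nu\ge1$ satisfy $a_\nu\ge K_k$, and let $\eta$ be a solution with $\|\eta-\eta^0\|_i\le a_i/K_k$ for $i\ge\nu$. Let $I\subset\{1,\dots,\nu\}$ have $k$ elements. Let $\beta$ be a closed odd $\C^2$-valued form, supported in $\Sigma_\nu\cup\Sigma_{\nu+1}$ and of norm at most $C_1$.

Then there is a form
\[
\beta'=d\xi+\sum_{\mu\ge\nu+2}c_\mu\Theta_\mu ,
\]
where the sum is finite, $c_\mu\in\C^2$, and $\xi$ is odd with $\xi(p_l)=0$ for $l\in I$, such that $\eta'=\eta+\beta+\beta'$ satisfies $\eta_1'\wedge\eta_2'=0$ and
\[
\frac{\|\eta'-\eta\|_i}{a_i}\le\frac{K_k}{a_\nu}\Bigl(\frac34\Bigr)^{|i-\nu|}\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
We use the complex structure of $\eta$, and write $\lesssim$ for inequalities up to a constant depending on $k$. Put
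\[
\Pi=\prod_{l\in I}(w-w(p_l)),\qquad\Pi_i=\prod_{l\in I}\max(r_i,r_l).
\]
Define $m_i=(r_i/r_\nu)^{1/2}$ for $i\le\nu$ and $m_i=(r_i/r_\nu)^{-k-1/2}$ for $i\ge\nu$. Define the weights
\[
\varpi_i=m_i\,\frac{\Pi_i}{\Pi_\nu}\,\frac{a_\nu^2}{a_i^2}.
\]
Since $\Pi_i=r_i^k$ for $i\ge\nu$ and $a_{i+1}\le a_i/0.99$, we have $\varpi_i\le(3/4)^{|i-\nu|}$. Consecutive weights are comparable. For $1$-forms $\beta$ and $2$-forms $\omega$ put
\[
|\beta|_*=\sup_i\frac{\|\beta\|_i}{a_i\varpi_i},\qquad|\omega|_*=\sup_i\frac{\|\omega\|_i}{a_i^2\varpi_i}.
\]
The linearisation of $\eta_1\wedge\eta_2$ is $\mathcal L(\beta)=\eta_1\wedge\beta_2+\beta_1\wedge\eta_2$. We claim that, on even $2$-forms, $\mathcal L$ has a linear right inverse $\mathcal S$, with values of the shape required for $\beta'$, such that $|\mathcal S\omega|_*\lesssim|\omega|_*$.

The claim implies the lemma. Indeed, with $\beta'=\mathcal S\omega$, the equation to be solved is
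\[
\omega=-\mathcal L(\beta)-(\beta+\mathcal S\omega)_1\wedge(\beta+\mathcal S\omega)_2 .
\]
We have $|\beta|_*\lesssim1/a_\nu$, and the wedge product is bounded for our norms since $\varpi_i\le1$. If $a_\nu$ is large in terms of $k$, the contraction principle gives a solution with $|\omega|_*\lesssim1/a_\nu$.

To prove the claim, let $|\omega|_*\le1$.

\smallskip
\emph{Step 1: removing $k+1$ moments.} Put $\rho_j=(w/r_\nu)^j\,\Pi_\nu/\Pi$ for $0\le j\le k$. The integral of $|\omega\,\Pi_\nu/\Pi|$ over $\Sigma_i$ is $\lesssim a_\nu^2m_i$. Hence $|\int\rho_j\omega|\lesssim a_\nu^2$. We shall cancel these moments with the forms $\mathcal L(0,\Theta_\mu)=\eta_1\wedge\Theta_\mu$, for $\nu+L\le\mu\le\nu+L+k$ and a suitable $L=L(k)\ge2$. So we need to invert the matrix
\[
\Bigl(\int_\Sigma\rho_j\,\eta_1\wedge\Theta_\mu\Bigr)_{j,\mu}.
\]

Let $L$ and $K_k$ tend to infinity. On the supports of these $\Theta_\mu$, the quotient $\Pi/w^k$ tends to $1$, and $(\eta-\eta^0)/a_{\nu+L}$ tends to $0$. Also $w/w(b_{\nu+L})-z/2^{\nu+L}$ tends to $0$ there, because the rescaled quasiconformal maps have dilatation tending to zero on compact subsets of $\C^*$. After rescaling the rows, our matrix is thus arbitrarily close to the matrix with entries
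\[
\pm\frac{2a_0}{a_{\nu+L}}\int_{2^{\mu-1}}^{2^\mu}\Bigl(\frac x{2^{\nu+L}}\Bigr)^{j-k}P(x)\,\frac{dx}y .
\]
On each of these intervals, $P$ is positive and $y$ has constant argument. The determinant is therefore, up to a factor of modulus one, the integral of a Vandermonde determinant of constant sign against a positive weight. It is bounded below in terms of $k$ only, and the entries are bounded above in terms of $k$ only.

So we can fix $L$, and $K_k$ large enough, such that our matrix has an inverse of norm $\lesssim1/a_\nu$. After subtracting from $\omega$ a combination of the $\eta_1\wedge\Theta_\mu$ with coefficients $\lesssim a_\nu$, we may assume that
\[
\int_\Sigma\frac{w^j\omega}\Pi=0\qquad(0\le j\le k).
\]

\emph{Step 2: a Cauchy transform.} Write $\zeta$ for the function $w$ at the point of integration, and put
\[
\psi=\kappa\,\Pi(w)\Bigl(\int_\Sigma\frac{\omega}{\Pi(\zeta)\,(w-\zeta)}\Bigr)dw .
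\]
For a suitable universal constant $\kappa$, this even $(1,0)$-form satisfies $d\psi=\omega$. The integral has at most logarithmic singularities, located at the $w(b_i)$ and the $w(p_l)$. So the equation holds on all of $\Sigma$, and $\psi(p_l)=0$ for $l\in I$.

By Fubini's theorem, the $L^1$-norm of $\psi$ on $\Sigma_h$ is
\[
\lesssim a_\nu^2\,\frac{\Pi_h}{\Pi_\nu}\sum_im_i\min\Bigl(1,\frac{r_h}{r_i}\Bigr).
\]
For $h\le\nu$ the sum is $\lesssim m_h$. For $h>\nu$, the vanishing of the moments allows us to replace the kernel $1/(w-\zeta)$ by $(\zeta/w)^{k+1}/(w-\zeta)$. The sum then becomes
\[
\sum_im_i\Bigl(\frac{r_i}{r_h}\Bigr)^{k+1}\min\Bigl(1,\frac{r_h}{r_i}\Bigr)\lesssim m_h .
\]
In both cases the $L^1$-norm is $\lesssim a_h^2\varpi_h$. The interior Schauder estimate for $\bar\partial$ gives the same bound in $C^{1,1/2}$, in the holomorphic charts.

Finally, define the odd function
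\[
\xi=\frac{(\psi\bar\eta_2,\,-\psi\bar\eta_1)}{|\eta_1|^2+|\eta_2|^2}.
\]
It vanishes at the $p_l$ for $l\in I$, it satisfies $|d\xi|_*\lesssim1$, and
\[
\mathcal L(d\xi)=d(\xi_1\eta_2-\xi_2\eta_1)=d\psi=\omega .
\]
This proves the claim.
\end{proof}

\subsection{Rounding the periods}

\begin{proof}[Proof of Theorem \ref{kummer}]
Lift the points of $M$ to $x_1,x_2,\ldots\in\C^2$. We may assume that the sequence $K_k$ is increasing.

If $M$ is infinite, take $a_0$ large, and choose the $t_j$ such that $a_\nu\to\infty$ and $a_{\lceil2\log r\rceil}^2=o(\gamma(r))$. If $M$ is finite, take all $t_j=1$, and $a_0$ large in terms of the cardinality of $M$. In both cases there is a non-decreasing sequence of integers $k(\nu)$, starting at $k(0)=0$ and with jumps at most $1$, which tends to the cardinality of $M$ and satisfies
\[
10\,K_{k(\nu)}\le a_\nu^{1/2}.
\]
Let $\nu_l$ be the first index with $k(\nu_l)=l$. Fix a path from $b_0$ to $p_{\nu_l}$ within $\Sigma_0\cup\dots\cup\Sigma_{\nu_l}$.

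We construct solutions $\eta^1,\eta^2,\dots$ such that:

\smallskip
1. the periods of $\eta^\nu$ on $\gamma_1,\dots,\gamma_\nu$ lie in $\Lambda$;

2. for $l\le k(\nu)$, the integral of $\eta^\nu$ along the $l$-th path lies in $x_l+\Lambda$.

\smallskip
Given $\eta^{\nu-1}$, first add a bounded vector multiple of $\Theta_{\nu+1}$ to bring the period on $\gamma_\nu$ into $\Lambda$. If $\nu=\nu_l$, add also the differential of a bounded odd bump function supported near $p_\nu$ and $\sigma(p_\nu)$, to obtain condition 2 for $l$. This defines $\beta$. Now apply Lemma \ref{step} with $I=\{\nu_l:l\le k(\nu)\}$, and put $\eta^\nu=\eta^{\nu-1}+\beta+\beta'$.

The form $\beta$ does not affect the conditions obtained at earlier steps. The form $\beta'$ does not affect conditions 1 and 2, since $\xi$ vanishes at $b_0$ and at the points $p_{\nu_l}$.

At every stage, the accumulated relative change on $\Sigma_i$ is at most
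\[
\sum_\nu\frac1{10}\,a_\nu^{-1/2}\Bigl(\frac34\Bigr)^{|i-\nu|}\le a_i^{-1/2}.
\]
This is at most $\delta$ when $a_0$ is large, and at most $1/K_{k(\nu)}$ for $i\ge\nu$. So the lemma applies at every step, and the $\eta^\nu$ converge on each block to a solution $\eta$.

All periods of $\eta$ lie in $\Lambda$. For the complex structure defined by $\eta$, the map $F=\int_{b_0}\eta:\Sigma\to A$ is holomorphic, and $F\circ\sigma=-F$. It descends to a non-constant holomorphic map from the $w$-plane to $A/\pm1$. This map lifts to an entire curve $h:\C\to X$, which contains $M$ by condition 2.

For large $r$, the disc $|w|\le r$ meets only blocks of index at most $\nu=\lceil2\log r\rceil$. The flat area of $F$ over this disc is thus $O(\nu a_\nu^2)$. The surface $X$ has an ample divisor which is the pull-back of an ample divisor of $A/\pm1$ minus an effective exceptional divisor. The first main theorem therefore gives
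\[
T_h(r)=O\bigl(a_{\lceil2\log r\rceil}^2\log^2r\bigr).
\]
By the choice of the $t_j$, this proves both assertions.
\end{proof}

\begin{remark}
Taking $M$ dense gives dense entire curves of order zero on every projective Kummer surface. In view of Theorems \ref{special} and \ref{kummer}, it is natural to ask whether every countable subset of a simply connected projective manifold with $c_1=0$ lies on an entire curve of order zero.
\end{remark}

\end{document}
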